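# Finite-entropy Poisson boundaries are free modulo the kernel

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every random walk of finite entropy on a countable group, almost all points of the Poisson boundary have the same stabilizer. In particular, a group with trivial amenable radical acts essentially freely on all such boundaries. The entropy hypothesis is sharp: on a finitely generated solvable group there are measures of barely infinite entropy whose boundary points have pairwise distinct stabilizers. Without any entropy hypothesis, we characterize algebraically the groups that act freely on all their Poisson boundaries, and those that admit non-constant stabilizers.

## 1. Introduction

Let $\mu$ be a probability measure on a countable group $G$. We always assume that its support generates $G$ as a group, and call $\mu$ *non-degenerate* if the support generates $G$ as a semigroup. Write $H(\mu)$ for the Shannon entropy, $h(\mu)=\lim H(\mu^{*n})/n$ for the asymptotic entropy, and $\check\mu(g)=\mu(g^{-1})$ for the reflected measure.

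*When is the action of $G$ on the Poisson boundary free, and if it is not, what are the point stabilizers?* This is the problem as formulated by Kaimanovich [18]; see also [1, 11]. The best previous results are the following.

* Erschler and Kaimanovich [11], building on [13], showed that every group with infinite conjugacy classes (ICC) has *some* finite-entropy measure with a free boundary action. They also determined which normal subgroups can be the stabilizer of almost every point.
* Stabilizers can vary from point to point. Erschler and Kaimanovich announced a totally non-free example on the finitary symmetric group (see [1]). Alpeev [1] constructed non-constant stabilizers for every non-C\*-simple group with trivial amenable radical. Such groups exist by Le Boudec [22].
* Alpeev [2], following Hartman and Kalantar, showed that $G$ is C\*-simple if and only if the action is free for a Baire-generic measure.
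* Cascioli, Gilabert Vio and Silva [7] proved freeness for all non-degenerate measures when $G$ has no non-trivial finite normal subgroup and no amenable normalish subgroup.

These results leave open the case of a general finite-entropy walk. To my knowledge, it was not known even whether a simple random walk can have non-constant stabilizers. We settle this.

**Theorem A.** *Suppose $H(\mu)<\infty$. There is an amenable normal subgroup $N\trianglelefteq G$ such that almost every point of the Poisson boundary of $(G,\mu)$ has stabilizer exactly $N$. The same $N$ works for $\check\mu$.*

The proof rests on an inequality for the Furstenberg entropy $h_\mu(X,\lambda)$ of an arbitrary stationary space. For $u,v\in G$ put
$$\rho(u,v)=\lim_{n\to\infty}\|\mu^{*n}*\delta_u-\mu^{*n}*\delta_v\|_1 .$$
The limit exists because the sequence is non-increasing.

**Theorem B.** *Suppose $H(\mu)<\infty$ and let $(X,\lambda)$ be a $\mu$-stationary space. If $k\ge1$, $p=\mu^{*k}(u)>0$ and $q=\mu^{*k}(v)>0$, then*
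$$h(\mu)-h_\mu(X,\lambda)\ \ge\ \frac{pq}{2k(p+q)}\;\rho(u,v)^2\;\lambda\{x: ux=vx\}.$$

**Corollary 1.** *Suppose $H(\mu)<\infty$.*

1. *If $G$ has trivial amenable radical, it acts essentially freely on its Poisson boundary.*
2. *If $\mu$ is non-degenerate and every proper quotient of $G$ is virtually nilpotent, then either the Poisson boundary is trivial or the action on it is essentially free.*
3. *A $\mu$-boundary $(X,\lambda)$ with $0<\lambda(\operatorname{Fix}a)<1$ for some $a\in G$ is not the Poisson boundary.*
4. *If $\mu$ is non-degenerate and $a\notin N$, there is $c=c(\mu,a)>0$ such that every stationary space satisfies $h_\mu(X,\lambda)\le h(\mu)-c\,\lambda(\operatorname{Fix}a)$.*

Part 1 covers Le Boudec's groups, for which a generic measure gives a non-free action. Part 2 covers all simple groups, all just-infinite groups and the finitary symmetric group.

Finite entropy cannot be replaced by any weaker moment condition on $\log(1/\mu)$. An action is *totally non-free* if the stabilizer map is injective on a conull set.

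**Theorem C.** *Let $G=\mathrm{Sym}(3)\wr\mathbb Z$, with word length $|\cdot|$. Let $\Phi:[0,\infty)\to[0,\infty)$ be non-decreasing with $\Phi(s)/s\to0$. There is a non-degenerate $\mu$ with*
$$\sum_g\mu(g)\,\Phi\big(|g|+\log(1/\mu(g))\big)<\infty$$
*whose Poisson boundary is non-trivial and totally non-free.*

Finally we treat arbitrary entropy. Call a subgroup $K\le G$ **switching** if for all finite sets $Q\subset G$ and $E\subset G/K$ there is $\sigma\in G$ such that

* **(S1)** every $q\in Q\cap K$ fixes $\sigma E$ pointwise;
* **(S2)** $q\sigma E\cap\sigma E=\varnothing$ for every $q\in Q\setminus K$.

Let $\mathrm{Sub}(G)\subset\{0,1\}^G$ be the compact space of subgroups.

**Theorem D.** *For every non-degenerate $\mu$, almost every stabilizer in the Poisson boundary is amenable and switching. Conversely, if $K$ is amenable and switching, there is a non-degenerate $\mu$ for which the support of the law of the stabilizer is the closure of the conjugacy class of $K$ in $\mathrm{Sub}(G)$. Consequently, among non-degenerate measures:*

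1. *$G$ acts essentially freely on all its Poisson boundaries if and only if it has no non-trivial amenable switching subgroup.*
2. *$G$ has a Poisson boundary with non-constant stabilizers if and only if it has a non-normal amenable switching subgroup.*

By Neumann's lemma, a normal subgroup $K$ is switching exactly when $G/K$ is ICC or trivial. So Theorem D extends the classification in [11] from normal subgroups to all subgroups. It also replaces the sufficient condition of [7] by a necessary and sufficient one. As an application, the C\*-simple group $F_2\wr\mathbb Z$ has a non-free Poisson boundary, so "generic" cannot be replaced by "every" in [2].

**The idea.** Gilabert Vio, Kravaris and Silva [15] proved that the circle is not the Poisson boundary of a finite-entropy walk on Thompson's group $T$. Their argument is a conditional version of a method of Erschler [9]. An element that fixes part of the boundary can be inserted at a positive proportion of times without changing the boundary point. If these insertions can be recovered from the position of the walk, the conditional entropy grows linearly. In [15] they are recovered from the nesting of intervals on the circle.

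We keep the insertions, but detect them with the Poisson boundary of the *reflected* walk, which exists for every group. It follows that an element fixing a positive-measure part of the forward boundary must fix almost all of the backward boundary. Reversing time then gives Theorem A.

Corollary 1(3) contains the first main theorem of [15]. Indeed, the stationary measure there has full support on the circle, so a non-trivial element fixing an interval has a fixed set of measure strictly between 0 and 1.

## 2. Preliminaries

Let $g_1,g_2,\dots$ be independent with law $\mu$. Put $w_n=g_1\cdots g_n$ and $\mathbf w=(w_n)_{n\ge0}$. Logarithms are natural, $I$ denotes mutual information, and $D(\cdot\|\cdot)$ denotes relative entropy.

A *stationary space* is a standard Borel $G$-space $X$ with a probability measure $\lambda=\mu*\lambda$. Its Furstenberg entropy is
$$h_\mu(X,\lambda)=\sum_g\mu(g)D(g\lambda\|\lambda)=I(g_1;g_1\mathbf x),$$
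where $\mathbf x$ has law $\lambda$ and is independent of the increments.

The Poisson boundary is a stationary space $(B,\nu)$, where $\nu$ is the law of the boundary point $\xi$ of $\mathbf w$. "Almost every" on $B$ refers to all the translates $g\nu$. If $\mu$ is non-degenerate, these are equivalent to $\nu$, and $\nu$ is ergodic. We use the following standard facts; see [17, 19, 21] for the first three.

**(P1)** For every shift-invariant Borel set $\mathcal E$ of paths there is a Borel set $A\subset B$ such that $1_{\mathcal E}(g\mathbf w)=1_A(g\xi)$ almost surely, for every $g\in G$.

**(P2)** For Borel $A\subset B$ and $g\in G$, almost surely
$$(gw_n\nu)(A)=\mathbb P(g\xi\in A\mid g_1,\dots,g_n)\longrightarrow 1_A(g\xi).$$
The bounded harmonic functions are exactly the functions $g\mapsto\mathbb E F(g\xi)$ with $F$ bounded and measurable. The lazy measure $\frac12(\delta_e+\mu)$ has the same Poisson boundary $(B,\nu)$.

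**(P3)** If $H(\mu)<\infty$, then $h_\mu(B,\nu)=h(\mu)$.

**(P4)** The action on $B$ is amenable [24]. Hence almost every stabilizer is amenable [3, Corollary 5.3.33].

We write $(\check B,\check\nu)$ for the Poisson boundary of $\check\mu$.

## 3. Proof of Theorem B

The computation is a relative version of the bounds on total variation by entropy increments in [5, 12]. It uses entropy along orbits, as in the entropy theory of stationary graphs and random coset spaces [4, 6].

We may assume $u\ne v$. Put $L_n=g_n\cdots g_1$, which has law $\mu^{*n}$. For a fixed $x\in X$ let
$$e_n(x)=H(L_nx)=-\sum_g\mu^{*n}(g)\log\mu^{*n}(gG_x).$$
This is a measurable function of $x$, bounded by $H(\mu^{*n})<\infty$. Define
$$\Delta_n=H(\mu^{*n})-\int e_n\,d\lambda .$$
Thus $\Delta_n$ is the entropy of $L_n$ given both $\mathbf x$ and $L_n\mathbf x$, and $\Delta_0=0$.

**Step 1: an upper bound.** The conditional law of $L_n\mathbf x$ given $g_1,\dots,g_n$ depends only on $L_n$. Also, $L_{n-1}\mathbf x$ has law $\lambda$, and $g_n$ is independent of $(g_1,\dots,g_{n-1},\mathbf x)$. The chain rule gives
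$$
\begin{aligned}
I(L_n;L_n\mathbf x)&=I(g_n;L_n\mathbf x)+I(g_1,\dots,g_{n-1};L_n\mathbf x\mid g_n)\\
&=h_\mu(X,\lambda)+I(L_{n-1};L_{n-1}\mathbf x).
\end{aligned}
$$
Since $L_n$ and $\mathbf x$ are independent, it follows that
$$n\,h_\mu(X,\lambda)=I(L_n;L_n\mathbf x)\le I\big(L_n;(\mathbf x,L_n\mathbf x)\big)=I(L_n;L_n\mathbf x\mid\mathbf x)=\int e_n\,d\lambda .$$
Hence
$$\Delta_n\le H(\mu^{*n})-n\,h_\mu(X,\lambda).\tag{1}$$

**Step 2: increments.** Write $L_{n+k}=L'L_k$, where $L'$ has law $\mu^{*n}$ and is independent of $L_k$. Then
$$I(L_k;L_{n+k})=H(\mu^{*(n+k)})-H(\mu^{*n}).$$
For fixed $x$ we have in the same way
$$I(L_kx;L_{n+k}x)=e_{n+k}(x)-\mathbb E\,e_n(L_kx).$$
Stationarity gives $\int\mathbb E\,e_n(L_kx)\,d\lambda(x)=\int e_n\,d\lambda$. Therefore
$$
\begin{aligned}
\Delta_{n+k}-\Delta_n&=\int\big[I(L_k;L_{n+k})-I(L_kx;L_{n+k}x)\big]\,d\lambda(x)\\
&\ge\int\big[I(L_k;L_{n+k})-I(L_kx;L_{n+k})\big]\,d\lambda(x)\\
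&=\int I(L_k;L_{n+k}\mid L_kx)\,d\lambda(x).
\end{aligned}\tag{2}
$$
The last two steps use that, for fixed $x$, the point $L_mx$ is a function of $L_m$.

**Step 3: exchanging $u$ and $v$.** Fix $x$, and let $P_y$ be the law of $L_{n+k}$ given $L_kx=y$. The law of $L_{n+k}$ given $L_k=g$ is $\mu^{*n}*\delta_g$. So
$$I(L_k;L_{n+k}\mid L_kx)=\sum_g\mu^{*k}(g)\,D(\mu^{*n}*\delta_g\,\|\,P_{gx}).$$
Suppose that $ux=vx=y$. Put
$$\alpha=\|\mu^{*n}*\delta_u-P_y\|_1,\qquad\beta=\|\mu^{*n}*\delta_v-P_y\|_1,$$
so that $\alpha+\beta\ge\rho(u,v)$. Keep only the terms $g=u$ and $g=v$. Pinsker's inequality and Cauchy–Schwarz give
$$I(L_k;L_{n+k}\mid L_kx)\ge\frac{p\alpha^2+q\beta^2}{2}\ge\frac{pq}{2(p+q)}\rho(u,v)^2 .$$
By (2), for every $n\ge0$,
$$\Delta_{n+k}-\Delta_n\ge\kappa:=\frac{pq}{2(p+q)}\,\rho(u,v)^2\,\lambda\{x:ux=vx\}.$$
Thus $\Delta_{jk}\ge j\kappa$. Apply (1) with $n=jk$, divide by $jk$, and let $j\to\infty$. ∎

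## 4. Proof of Theorem A

Let $S$ be the monoid generated by the support of $\mu$.

**Lemma 2.** *Let $u,v\in G$. If $\rho(su,sv)=0$ for every $s\in S$, then $u^{-1}\eta=v^{-1}\eta$ for $\check\nu$-almost every $\eta\in\check B$.*

*Proof.* Applying group inversion to the hypothesis gives
$$\|\delta_{u^{-1}s^{-1}}*\check\mu^{*n}-\delta_{v^{-1}s^{-1}}*\check\mu^{*n}\|_1\to0 .$$
Convolve with $\check\nu$ and use $\check\mu^{*n}*\check\nu=\check\nu$. This gives $u^{-1}s^{-1}\check\nu=v^{-1}s^{-1}\check\nu$ for all $s\in S$.

The $\check\mu$-walk $(\check w_n)$ stays in $S^{-1}$, so $u^{-1}\check w_n\check\nu=v^{-1}\check w_n\check\nu$ for all $n$. By (P2), its boundary point $\eta$ satisfies $1_A(u^{-1}\eta)=1_A(v^{-1}\eta)$ almost surely, for every Borel $A$. Now let $A$ run through a countable family that separates points. ∎

**Proposition 3.** *If $H(\mu)<\infty$ and $\nu(\operatorname{Fix}a)>0$, then $\check\nu(\operatorname{Fix}a)=1$.*

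*Proof.* Replace $\mu$ by $\frac12(\delta_e+\mu)$. This preserves $S$, both boundaries, and the finiteness of the entropy. Any two elements of $S$ now lie in the support of a common power $\mu^{*k}$.

The set of paths that eventually stay in $S$ is shift-invariant and contains $\mathbf w$. By (P1), it almost surely contains $a\mathbf w$ on the event $\{a\xi=\xi\}$. On the same event, $(w_n\nu)(\operatorname{Fix}a)\to1$ by (P2). This event has positive probability, so there is $u\in S$ with
$$v:=au\in S\qquad\text{and}\qquad\nu\{b:ub=vb\}=(u\nu)(\operatorname{Fix}a)>0 .$$
(If $\mu$ is non-degenerate, one can simply take $u=e$.)

For each $s\in S$, apply Theorem B to $(B,\nu)$ and the pair $su,sv$. The left side vanishes by (P3), while
$$\nu\{b:sub=svb\}=\nu\{b:ub=vb\}>0.$$
Hence $\rho(su,sv)=0$. Lemma 2 now gives $u^{-1}\eta=u^{-1}a^{-1}\eta$, that is $a\eta=\eta$, for $\check\nu$-almost every $\eta$. ∎

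*Proof of Theorem A.* Since $H(\check\mu)=H(\mu)$, Proposition 3 also applies to $\check\mu$. So for each $a\in G$, the numbers $\nu(\operatorname{Fix}a)$ and $\check\nu(\operatorname{Fix}a)$ are both 0 or both 1. Define the subgroup
$$N=\{a:\nu(\operatorname{Fix}a)=1\}=\{a:\check\nu(\operatorname{Fix}a)=1\}.$$
As $G$ is countable, $N$ is the stabilizer of $\nu$-almost every point of $B$ and of $\check\nu$-almost every point of $\check B$.

Let $s\in\operatorname{supp}\mu$ and $a\in N$. Stationarity gives $s\nu\ll\nu$, so
$$\nu(\operatorname{Fix}(s^{-1}as))=(s\nu)(\operatorname{Fix}a)=1.$$
Thus $s^{-1}Ns\subset N$. In the same way, $s^{-1}\check\nu\ll\check\nu$ gives $sNs^{-1}\subset N$. The support generates $G$, so $N$ is normal.

It follows that the stabilizer equals $N$ almost everywhere for all translates of $\nu$ and $\check\nu$ as well. Finally, $N$ is amenable by (P4). ∎

*Proof of Corollary 1.* Parts 1 and 3 are immediate from Theorem A.

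For part 2, suppose $N\ne\{e\}$. By (P2), every bounded harmonic function descends to the virtually nilpotent group $G/N$. Bounded harmonic functions of non-degenerate walks on such groups are constant (see [13]).

For part 4, passing to the lazy measure preserves stationary spaces and halves all Furstenberg entropies. By (P3) it also halves $h(\mu)$. So we may assume $\mu(e)>0$. Since $\check\nu(\operatorname{Fix}a)=0$, Lemma 2 gives an $s\in G$ with $\rho(s,sa)>0$. Apply Theorem B with $u=s$ and $v=sa$. ∎

## 5. Proof of Theorem C

We adapt Kaimanovich's device of erasing lamps over intervals of infinite mean length (see [19]). Here only a non-normal subgroup of each lamp is erased.

Let $t$ generate $\mathbb Z$, and identify $\mathrm{Sym}(3)$ with the lamp group at $0$. We use the generating set $\mathrm{Sym}(3)\cup\{t^{\pm1}\}$; another finite generating set only changes the constants. Let $k_i=t^i(12)t^{-i}$ be the transposition $(12)$ at site $i$. Put
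$$M=\langle k_i:i\in\mathbb Z\rangle,\qquad M_r=\langle k_i:|i|\le r\rangle.$$

**The measure.** Choose positive integers $r_1<r_2<\cdots$ with
$$\sum_j 1/r_j\le\tfrac12,\qquad\sum_j\Phi(15r_j)/r_j<\infty.$$
Let $R=r_j$ with probability $1/r_j$, and let $R=0$ otherwise. Then $\mathbb ER=\infty$. Let $\mu$ be the law of $m\,b\,t^{\varepsilon}$, where:

* given $R$, the element $m$ is uniform in $M_R$;
* $b$ is uniform in $\mathrm{Sym}(3)$;
* $\varepsilon=1$ with probability $2/3$, and $\varepsilon=-1$ otherwise;
* $(R,m)$, $b$ and $\varepsilon$ are independent.

This measure is non-degenerate. A step $g$ produced with $R=r_j$ has $|g|\le9r_j$ and
$$\log(1/\mu(g))\le\log\big(18\,r_j\,2^{2r_j+1}\big)\le6r_j.$$
Only finitely many steps can be produced with $R=0$. The moment condition follows.

**Bounded harmonic functions are right $M$-invariant.** Fix $i\in\mathbb Z$ and put $X_n=\varepsilon_1+\dots+\varepsilon_n$. Let $\tau$ be the first $n$ with $|i-X_{n-1}|\le R_n$. Since $\mathbb ER=\infty$, Borel–Cantelli gives $R_n\ge|i|+n$ infinitely often. So $\tau<\infty$ almost surely.

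For $n<\tau$, the element $k_{i-X_{n-1}}$ commutes with $m_nb_n$. Hence
$$k_iw_{\tau-1}=w_{\tau-1}k_{i-X_{\tau-1}}.$$
Form a path $\mathbf w'$ by replacing $m_\tau$ with $k_{i-X_{\tau-1}}m_\tau$. Conditionally on all the $R_n$ and $\varepsilon_n$, this translates one uniform variable by a fixed element of its group. So $\mathbf w'$ is again a $\mu$-walk, and $k_iw'_n=w_n$ for $n\ge\tau$.

For a bounded harmonic $f$ and any $x\in G$, we get
$$|f(xk_i)-f(x)|=|\mathbb Ef(xk_iw'_n)-\mathbb Ef(xw_n)|\le2\|f\|_\infty\,\mathbb P(\tau>n)\to0.$$

**The boundary.** Put $\Lambda=\mathrm{Sym}(3)/\langle(12)\rangle$, and identify this set with $\mathbb Z/3$. A point of $G/M$ consists of a finitely supported configuration $\mathbb Z\to\Lambda$ and a position in $\mathbb Z$.

The process $w_nM$ resamples the lamp at the current position uniformly and then moves by $\varepsilon$. It is therefore a finitely supported random walk on $(\mathbb Z/3)\wr\mathbb Z$ with non-zero drift. The Poisson boundary of such a walk is its space of limit configurations ([20, Theorem 3.6.6]; see also [14]).

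By the previous step, this chain and the $\mu$-walk have the same bounded harmonic functions. So the Poisson boundary of $(G,\mu)$ is $\Lambda^{\mathbb Z}$, with the natural $G$-action and the law of the limit configuration $\zeta$. It is non-trivial because $\zeta(0)$ is uniform.

The intersection of $G_\zeta$ with the lamp group at $i$ is the stabilizer of $\zeta(i)$ in $\mathrm{Sym}(3)$. The three points of $\Lambda$ have distinct stabilizers, so $G_\zeta$ determines $\zeta$. ∎

## 6. Proof of Theorem D

### 6.1. Stabilizers are amenable and switching

Let $\mu$ be non-degenerate. Amenability is (P4). Let $\mathcal A$ be a countable $G$-invariant algebra of Borel subsets of $B$ that separates points and contains every $\operatorname{Fix}q$.

Let $A\in\mathcal A$ have positive measure and let $Z\subset G$ be finite. By (P2) there are $x_j\in G$ with $\nu(x_j^{-1}A)\to1$. Since $z\nu\ll\nu$ for all $z$, we get $\nu\{b:x_jZb\subset A\}\to1$. There are only countably many pairs $(A,Z)$. So almost every $b$ has the following property:

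> For every $A\in\mathcal A$ containing $b$ and every finite $Z\subset G$, some $\sigma\in G$ satisfies $\sigma Zb\subset A$.

Fix such a $b$ and a finite $Q\subset G$. For $q\in Q\cap G_b$, put $A_q=\operatorname{Fix}q$. For $q\in Q\setminus G_b$, choose $A'\in\mathcal A$ containing $b$ but not $qb$, and put $A_q=A'\setminus q^{-1}A'$. In this second case $b\in A_q$ and $qA_q\cap A_q=\varnothing$.

Apply the property to $A=\bigcap_{q\in Q}A_q$, and identify $G/G_b$ with the orbit $Gb$. This gives (S1) and (S2) for $E=Zb$.

### 6.2. Construction of the measure

The construction combines the record-time method and forests of [11, 13] with Følner averaging as in [1, 21, 23]. In [7], a related recurrence condition is used to make conjugates of a subgroup converge along the walk. The additional task here is to make the limit equal to the stabilizer.

Let $K$ be amenable and switching. If $K=G$, take a non-degenerate measure with trivial boundary [21, 23]. Assume now that $K\ne G$, and put $Y=G/K$ and $o=K\in Y$. The set $Y$ is infinite, since otherwise (S2) would fail for $E=Y$.

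In the definition of switching we may also require $\sigma E$ to avoid a given finite set $E'\subset Y$. Indeed, by Neumann's lemma there are $|E'|+1$ pairwise disjoint translates $\gamma_iE$. Apply the definition to their union, obtaining $\sigma'$. One of the sets $\sigma'\gamma_iE$ misses $E'$, and we take $\sigma=\sigma'\gamma_i$.

Enumerate $G=\{c_1,c_2,\dots\}$ and put $\Gamma_1=\{e,c_1^{\pm1}\}$. Given the finite symmetric set $\Gamma_r\ni e$, let $W_r=\Gamma_r^{\,r^2}$ be the set of products of $r^2$ of its elements. Then choose, in this order:

* a finite non-empty $F_r\subset K$ with $|qF_r\triangle F_r|\le|F_r|/r$ for all $q\in K\cap W_r^2$;
* an element $\sigma_r$ satisfying (S1) and (S2) for $Q=W_r^2\cup F_r$ and $E=W_ro$, such that $C_r:=\sigma_rW_ro$ is disjoint from $W_r^2o$;
* a finite symmetric set $\Gamma_{r+1}\supset\Gamma_r\cup F_r\sigma_r\cup W_r\sigma_rW_r\cup\{c_{r+1}\}$.

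To sample a step, first draw a *level* $R$ with $\mathbb P(R\ge r)=1/r$ for $r\ge1$. Given $R=r$, the step is the *filler* $c_r$ with probability $2^{-r}$. Otherwise it is the *spike* $f\sigma_r$, with $f$ uniform in $F_r$.

The resulting measure $\mu$ has full support. Every step of level less than $r$ lies in $\Gamma_r$. We keep the levels and types of the steps as part of the probability space.

### 6.3. A forest on $Y$

Put $V_r=W_rC_r$. By construction,
$$V_r\subset W_{r+1}o\setminus W_ro,$$
so the sets $V_r$ are pairwise disjoint. Define a map $\pi$ on their union by
$$\pi(wc)=wo\qquad(w\in W_r,\ c\in C_r).$$
This is well defined: if $wC_r$ meets $w'C_r$, then $w^{-1}w'\in K$ by (S2).

The *ancestors* of $y\in Y$ are the points $y,\pi(y),\pi^2(y),\dots$, for as long as they are defined. The set $\pi(V_r)\subset W_ro$ misses every $V_s$ with $s\ge r$. Hence **each point has at most one ancestor in each $V_r$.**

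### 6.4. Records

Call $r$ *bad* if at least one of the following holds:

* none of the first $r^2$ steps has level greater than $r$;
* the first two steps of level at least $r$ both have level exactly $r$;
* the first step of level at least $r$ is a filler.

The probability that $r$ is bad is at most
$$\beta_r=\Big(1-\frac1{r+1}\Big)^{r^2-1}+\frac1{(r+1)^2}+2^{-r}.$$
This is summable, so almost surely only finitely many $r$ are bad.

Condition on the first step being a spike of level $r_*$. The probability that some $r\ge r_*$ is bad is then at most
$$\frac1{r_*+1}+\sum_{r\ge r_*}\beta_r,\tag{3}$$
which is less than 1 for large $r_*$.

Let $1=t_1<t_2<\cdots$ be the strict record times of the levels, and let $r_1<r_2<\cdots$ be the record levels. Put $x_k=w_{t_k-1}$. Say that $k$ is *good for* $g\in G$ if $g\in\Gamma_{r_k}$ and no $r\ge r_k$ is bad. Almost surely, for every $g$, all large $k$ are good for $g$. If $k$ is good for $g$, then it is good for $e$, and $k+1$ is good for $g$.

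Let $k$ be good for $g$, and write $r=r_k$. Then $t_{k+1}\le r^2$, the step at time $t_k$ is a spike, and all other steps before time $t_{k+1}$ have level less than $r$. So for $t_k\le n<t_{k+1}$,
$$w_n=x_kf\sigma_rz\qquad\text{with } f\in F_r\text{ and } x_k,\,gx_k,\,z\in W_r .$$
By (S1), $f$ fixes $C_r$ pointwise. Therefore
$$gw_no=gx_k\sigma_rzo\in V_r,\qquad\pi(gw_no)=gx_ko .\tag{4}$$
The same holds with $e$ in place of $g$. Taking $n=t_{k+1}-1$, we obtain
$$gx_{k+1}o=x_{k+1}o\iff gx_ko=x_ko.\tag{5}$$
For the forward implication, apply $\pi$. For the reverse implication, $x_k^{-1}gx_k$ lies in $K\cap W_r^2$, so it fixes $C_r$ pointwise.

By (5), the subgroups $x_kKx_k^{-1}$ converge almost surely to a subgroup $K_\infty$. Moreover, for any $k$ that is good for $g$,
$$g\in K_\infty\iff gx_ko=x_ko.\tag{6}$$

### 6.5. The stabilizer of $\xi$ is $K_\infty$

Fix $g\in G$.

**Almost surely on $\{g\notin K_\infty\}$ we have $g\xi\ne\xi$.** For $y\in Y$, let $\mathcal E_y$ be the set of paths $(v_n)$ such that $y$ is an ancestor of $v_no$ for all large $n$. These are countably many shift-invariant Borel sets.

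Take $k$ good for $g$, and put $y=x_{k+1}o$. By (4) and (6), $y$ and $gy$ are distinct points of $V_{r_k}$. Iterating (4) shows that for all $n\ge t_{k+1}$, the point $y$ is an ancestor of $w_no$ and $gy$ is an ancestor of $gw_no$. By uniqueness of ancestors in $V_{r_k}$, the point $y$ is not an ancestor of $gw_no$. So $\mathbf w\in\mathcal E_y$ and $g\mathbf w\notin\mathcal E_y$, and (P1) gives the claim.

**Almost surely on $\{g\in K_\infty\}$ we have $g\xi=\xi$.** Let $A\subset B$ be Borel, and put
$$\varphi(x)=(x\nu)(A)\in[0,1],\qquad \Psi=1_A(g\xi)-1_A(\xi).$$
Let $\mathcal G_n$ be generated by all the data of the first $n-1$ steps, together with the level and type of step $n$. These $\sigma$-algebras increase, and $\mathbb E[\Psi\mid\mathcal G_n]\to\Psi$ almost surely.

On the event that step $n$ is a spike of level $r$, (P2) gives
$$\mathbb E[\Psi\mid\mathcal G_n]=\frac1{|F_r|}\sum_{f\in F_r}\big[\varphi(gw_{n-1}f\sigma_r)-\varphi(w_{n-1}f\sigma_r)\big].$$
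Evaluate this at $n=t_k$, where $k$ is good for $g$. By (6), $gx_k=x_kq$ with $q\in K\cap W_{r_k}^2$. So the right side has absolute value at most
$$|qF_{r_k}\triangle F_{r_k}|/|F_{r_k}|\le1/r_k.$$
Letting $k\to\infty$ gives $\Psi=0$. A countable separating family of sets $A$ now gives the claim.

Since $G$ is countable, $G_\xi=K_\infty$ almost surely.

### 6.6. The support

Let $\Sigma\subset\mathrm{Sub}(G)$ be the support of the law of $G_\xi$. Since $K_\infty$ is a limit of conjugates of $K$, the set $\Sigma$ lies in the closure of the conjugacy class of $K$.

Let $Q\subset G$ be finite. Choose $r_*$ so large that $Q\subset\Gamma_{r_*}$ and the bound (3) is less than 1. With positive probability, the first step is a spike of level $r_*$ and no $r\ge r_*$ is bad. On that event, $k=1$ is good for every $g\in Q$. As $x_1=e$, (6) gives $K_\infty\cap Q=K\cap Q$. Hence $K\in\Sigma$.

The set $\Sigma$ is closed, and it is conjugation-invariant because $\nu$ is quasi-invariant. So $\Sigma$ is the closure of the conjugacy class of $K$.

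Statements 1 and 2 of Theorem D follow from this and §6.1. For statement 2, note that if almost all stabilizers are normal, then the stabilizer map is $G$-invariant, and hence constant by ergodicity. ∎

### 6.7. A C\*-simple example

Let $G=F_2\wr\mathbb Z$, where $F_2=\langle a,b\rangle$ is the lamp group at $0$ and $t$ generates $\mathbb Z$. This group is C\*-simple (see [7, §3.1]). The subgroup $K=\bigoplus_{\mathbb Z}\langle a\rangle$ is abelian and not normal. We check that it is switching.

A point of $G/K$ consists of a finitely supported configuration $\mathbb Z\to F_2/\langle a\rangle$ and a position. Given $Q$ and $E$, choose $\ell$ so that all their configurations are supported in $[-\ell,\ell]$ and all shifts occurring in $Q$ have size at most $\ell$. Put $p=2\ell+1$ and $\sigma=t^pbt^p$. Every point of $\sigma E$ has its leftmost non-trivial lamp at $p$.

Apply $q=(\psi,j)\in Q$ to such a point. If $\psi$ takes a value outside $\langle a\rangle$, the leftmost non-trivial lamp of the image is at a site at most $\ell$. Otherwise it is at $p+j$. This proves (S2). If $q\in K$, then $j=0$ and $q$ changes no lamp, which proves (S1).

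By Theorem D, $F_2\wr\mathbb Z$ has a Poisson boundary with non-constant stabilizers. By Theorem A, it acts essentially freely on the Poisson boundary of every finite-entropy measure.
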